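# On the global existence and stability of a three-dimensional supersonic conic shock wave for the full Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the supersonic conic shock attached to a slender circular cone is globally stable as a solution of the three-dimensional steady full Euler equations. Both the body and the incoming flow may be perturbed, no symmetry is assumed, and the flow carries vorticity and variable entropy. The adiabatic exponent and the supersonic Mach number are arbitrary, and the perturbations are small in a Gevrey class of index less than 2. Downstream, the shock slope, the pressure and the flow direction converge to those of the Taylor–Maccoll flow. The density and the speed converge outside an entropy layer on the body, inside which their gradients in general grow without bound. For cones that are not slender, we reduce nonlinear stability to a lower bound for an explicit determinant.

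## §1. Introduction

A uniform supersonic stream that meets a sharp circular cone along its axis produces an attached conic shock, behind which the flow is self-similar [8], [21]. The basic stability question is whether this configuration persists in the whole space when the body and the stream are perturbed. Li, Witt and Yin [16] gave a positive answer for non-symmetric perturbations of the stream in the potential flow model. A curved shock, however, generates entropy variations and vorticity, which that model discards. Here we treat the Euler equations
$$
\operatorname{div}(\rho\mathbf u)=0,\qquad \operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\qquad \operatorname{div}(\rho B\mathbf u)=0,\tag{1.1}
$$
where $B=\frac12|\mathbf u|^2+\frac{c^2}{\gamma-1}$, $c^2=\gamma p/\rho$ and $\gamma>1$. The entropy is measured by $A=p/\rho^\gamma$.

Let $(z,r,\theta)$ be cylindrical coordinates, and put
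$$t=\log z,\qquad s=r/z,\qquad \partial=(\partial_t,\partial_\theta).$$
The uniform stream has velocity $q_0e_z$, pressure $p_0$, density $\rho_0$ and Mach number $M_\infty=q_0/c_0>1$. The background is a Taylor–Maccoll flow $(\hat{\mathbf u},\hat p,\hat\rho)(s)$ between the cone $s=b_0$ and the shock $s=s_0$, continued analytically a little beyond both. The *weak* flow past a given cone is the one with the smallest $s_0$.

The perturbed body is $s=b_0+b(t,\theta)$, and the velocity is required to be tangent to it. The incoming flow is a smooth solution of (1.1) in $\{z>0,\ s>s_1\}$, where $s_1<s_0$ is fixed. Let $U^-$ be its deviation from the uniform stream, in cylindrical components. For $|s-s_0|<s_0-s_1$ we assume that
$$
(b,U^-)=0\ \text{ for }t\le0,\qquad |\partial_{t,s,\theta}^\alpha(b,U^-)|\le\varepsilon e^{-t}(|\alpha|!)^\nu\ \text{ for all }\alpha .\tag{1.2}
$$
Across the unknown shock $s=s_0+\xi(t,\theta)$ we impose the Rankine–Hugoniot and entropy conditions.

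**Theorem 1.1.** *Let $\gamma>1$, $M_\infty>1$, $0<a<1$ and $1<\nu<\frac2{2-a}$. There is $b_*=b_*(\gamma,M_\infty,a)>0$ such that the weak flow past any cone with $0<b_0<b_*$ has the following property.*

*If (1.2) holds with $\varepsilon$ sufficiently small, there is a unique global solution that equals the background for $z\le1$ and consists of a $C^\infty$ shock and a $C^\infty$ flow, with $u_z>c$, between the body and the shock. With $\mathfrak d=r-(b_0+b)z$, it satisfies for $z\ge1$*
$$
|\xi|+|\partial\xi|+|p-\hat p|+z|\nabla(p-\hat p)|+\Big|\frac{\mathbf u}{|\mathbf u|}-\frac{\hat{\mathbf u}}{|\hat{\mathbf u}|}\Big|\le C\varepsilon z^{-a},\tag{1.3}
$$
$$
|\rho-\hat\rho|+|\mathbf u-\hat{\mathbf u}|\le C\varepsilon(1+z\mathfrak d)^{-a/2}.\tag{1.4}
$$

Apart from ensuring $u_z>c$, slenderness is used only to bound a determinant $D(\lambda,k)$. It is defined in (4.8) from a single linear second-order ODE.

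**Theorem 1.2.** *Consider any Taylor–Maccoll flow with $u_z>c$ on $[b_0,s_0]$. Suppose that for some $a_*\in(0,1)$ and $c_1,n_1>0$,*
$$
|D(\lambda,k)|\ge c_1(1+|\lambda|+|k|)^{-n_1}\qquad(\operatorname{Re}\lambda\ge-a_*,\ k\in\mathbb Z).\tag{H}
$$
*Then the conclusion of Theorem 1.1 holds for $0<a<a_*$ and $1<\nu<\frac2{2-a}$.*

**Remark 1.1.** Every index $\nu\in(1,2)$ is reached by taking $a$ close to 1. Condition (1.2) allows small compactly supported bumps of any shape in a Gevrey class of index below $\nu$. It also allows incoming flows that already carry vorticity and entropy variations, such as parallel flows with non-uniform speed and density.

**Remark 1.2.** The non-uniformity in (1.4) cannot be removed. We have $A=\hat A$ on the body, and by Lemma 5.2 each streamline behind the shock approaches the body at distance $O(1/z)$. Since $A$ is constant on streamlines, unless $A\equiv\hat A$ there is $c_2>0$ such that, for large $z$,
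$$\sup_{r,\theta}|A-\hat A|\ge c_2,\qquad \sup_{r,\theta}|\partial_rA|\ge c_2z .$$
Thus the uniform convergence found in [16] for potential flow fails for (1.1). Such entropy layers have been known in aerodynamics since Ferri [11].

**Remark 1.3.** Heuristically, the layer has thickness $z^{-2}$ in $s$ and carries a cross-flow of size $\varepsilon/z$. A shear instability at angular wavenumber $k$ would set in at $z\sim k^{1/2}$ and amplify by $\exp(C\varepsilon k^{1/2})$. This suggests that the index 2 is sharp. We do not prove this.

**Remark 1.4.** Theorem 1.1 fixes the Mach number and then takes the cone slender. The regime of [16], in which $b_0q_0$ is large, is different. We have not verified (H) there.

We briefly describe earlier work. For axisymmetric irrotational flow, global piecewise smooth solutions were obtained in [7], [9], [14]. Global BV solutions for axisymmetric isentropic or isothermal models were obtained in [17], [22], [2]; see [3] for an inverse problem. Non-symmetric potential flow was treated near the vertex in [4], globally under an artificial wall condition in [23], and globally under the physical wall condition in [16], with decay rates below $\frac12$. For rotational flow, local results near the vertex are due to Chen [5] (full Euler, axisymmetric) and Chen and Li [6] (isentropic, non-symmetric). We know of no earlier global result for non-symmetric Euler flow past a cone.

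The proof has two parts. The first is linear decay. The acoustic part of the linearized problem is a damped wave equation, but it is coupled, with an apparent loss of a derivative, to the vorticity and entropy produced at the shock. We recover this derivative by an integration by parts, which works because convected and acoustic waves do not resonate.

The second part deals with the layer. There the Lipschitz norm grows exponentially in $t$, so that ordinary energy estimates do not close. We estimate the responsible term in two ways: with the large coefficient $e^{(2-a)t}$, and with the small coefficient $e^{-at}$ at the cost of one derivative. Balancing the two gives the index $2/(2-a)$.

We use the substitution principle of Munk and Prim [20] and the shock theory of Majda and Métivier [18], [19]. The separation of acoustic and convected waves is in the spirit of Goldstein [12]. Absorbing derivative losses by a shrinking Gevrey radius is a standard device; see [15], and [10] for boundary layers.

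Section 2 studies the background and §3 reformulates the problem. Linear decay and condition (H) are treated in §4, and higher derivatives in §5. The theorems are proved in §6. Two computations are deferred to the Appendix.

We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. The tensor of all $N$-th derivatives in $(t,\theta)$ is denoted by $\partial^Nf$ and carries the Euclidean norm.

## §2. The self-similar background flow

In spherical coordinates $(R,\varphi,\theta)$ the background velocity is $u(\varphi)e_R+v(\varphi)e_\varphi$. Fix a shock angle $\varphi_s\in(\arcsin M_\infty^{-1},\frac\pi2)$. A subscript $s$ denotes the value at $\varphi_s$. Put $v_1=q_0\sin\varphi_s$, $v_2=-v_s$ and $J=v_1-v_2$. The shock relations [8] give, at $\varphi_s$,
$$
\begin{gathered}
u=v_1\cot\varphi_s,\qquad \rho v_2=\rho_0v_1,\qquad p=p_0+\rho_0v_1J,\\
J=\frac2{\gamma+1}\Big(v_1-\frac{c_0^2}{v_1}\Big),\qquad c^2-v_2^2=\frac{\gamma+1}2v_2J,\qquad \frac1{\gamma A}\frac{dA}{dv_1}=\frac{(\gamma-1)J^2}{c^2v_1}.
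\end{gathered}\tag{2.1}
$$
Let $K_0$ be the Bernoulli constant and $q^2=u^2+v^2$, so that $c^2=(\gamma-1)(K_0-q^2/2)$. The Taylor–Maccoll equations are
$$
u'=v,\qquad v'=-u-\frac n\Delta,\qquad\text{where}\quad n=u+v\cot\varphi,\quad \Delta=1-\frac{v^2}{c^2}.\tag{2.2}
$$
With $\mu=\rho\sin\varphi$ and $m=-\mu v$, conservation of mass reads $m'=2\mu u$.

**Lemma 2.1.** (i) *The solution extends down to an angle $\varphi_c>0$ at which $v$ first vanishes. On $[\varphi_c,\varphi_s]$ one has $\Delta>0$, $0<n\le u$ and $v'\le-u$.*

(ii) *For small $J$, with constants independent of $J$,*
$$
\begin{gathered}
\varphi_c+|\hat{\mathbf u}-q_0e_z|\lesssim J^{1/4},\qquad u,\ c,\ \rho,\ q^2-c^2\asymp1,\\
\mu\asymp\varphi,\qquad |\mu'|+|v'|\lesssim1,\qquad \varphi-\varphi_c\lesssim|v|\lesssim\varphi .
\end{gathered}
$$

**Proof.** We have $n'=-n(1+\Delta^{-1})\cot\varphi$ and $n_s=J\cot\varphi_s$, so $n>0$. As long as $v<0$, (2.2) gives $(c^2)'<0$ and
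$$
-\Delta'\ge\frac{2u|v|}{c^2},\qquad \cot\varphi<\frac u{|v|},\qquad 0\le-\big(\log(n\sin^2\varphi)\big)'=\frac{v^2\cot\varphi}{c^2\Delta}\le-\frac{\Delta'}{2\Delta}.\tag{2.3}
$$
Hence $\Delta\ge\Delta_s$ and $n\sin^2\varphi\ge n_s\sin^2\varphi_s$. Since $n\le u\le\sqrt{2K_0}$, the function $v$ must vanish before $\varphi$ reaches 0. This proves (i).

For (ii), $u$ and $c$ are bounded and are smallest at the shock. By (2.1), $n_s\asymp\Delta_s\asymp J$, so (2.3) gives $n\sin^2\varphi\lesssim(J\Delta)^{1/2}$. As $n=u$ at $\varphi_c$, we get $\varphi_c\lesssim J^{1/4}$. Also
$$u_r=n\sin\varphi\lesssim\min(\varphi,J^{1/2}/\varphi)\le J^{1/4}.$$
Next, (2.3) yields $(\log(n/\Delta))'\ge u(1-3\Delta)/(\Delta|v|)$. Thus $n/\Delta\le\max(n_s/\Delta_s,3u)\lesssim1$, and
$$u_z'=\frac{n\sin\varphi}\Delta\lesssim\min\Big(\varphi,\frac{J^{1/2}}{\Delta^{1/2}\varphi}\Big)\le J^{1/4}\Delta^{-1/4}.$$
The first inequality in (2.3) gives $\Delta\gtrsim\varphi_s-\varphi$, so $|u_z-q_0|\lesssim J^{1/4}$. The remaining bounds follow from (2.2) and (2.3). ∎

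The slope $b_0=\tan\varphi_c$ is a positive continuous function of $J$ that tends to 0 with $J$. So the weak flow exists for all small $b_0$, its strength $J$ tends to 0 with $b_0$, and it satisfies $u_z>c$.

## §3. Reduction to a problem in a fixed domain

From now on the background is any Taylor–Maccoll flow with $u_z>c$.

Following [20], replace $(\mathbf u,\rho)$ behind the shock by
$$\big((\hat A/A)^{1/(2\gamma)}\mathbf u,\ (A/\hat A)^{1/\gamma}\rho\big).$$
This leaves the pressure, the flow direction and the Mach number unchanged, and the new fields solve the isentropic Euler equations. Their enthalpy $h=c^2/(\gamma-1)$ is a function of $p$. Their Bernoulli function is $K=(\hat A/A)^{1/\gamma}B$. Conversely, the physical flow is recovered by transporting $B$ along streamlines from the shock, across which it is continuous. We work with the new fields.

Put $X=(u_r,u_\theta)/u_z$ and $\Gamma=1+|X|^2$, so that $u_z^2=2(K-h)/\Gamma$. Put also
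$$
\mathcal T=\partial_t-s\partial_s,\qquad \nabla'=(\partial_s,s^{-1}\partial_\theta),\qquad \mathcal D=\mathcal T+X\cdot\nabla',\qquad \operatorname{div}X=\partial_sX_1+\frac{X_1+\partial_\theta X_2}s .
$$
The equations are equivalent to
$$
\begin{cases}
c^{-2}\mathcal Dh-u_z^{-2}\mathcal Th+\operatorname{div}X=0,\\
u_z^2\big(\mathcal DX+s^{-1}X_2(-X_2,X_1)\big)+\nabla'h-X\mathcal Th=0,\\
\mathcal DK=0.
\end{cases}\tag{3.1}
$$
Subtract $X/(\Gamma u_z^2)$ times the second line from the first, and multiply the second line by $I-XX^T/\Gamma$. The principal part of the first three equations becomes
$$
H\mathcal D\begin{pmatrix}h\\X\end{pmatrix}+\begin{pmatrix}\operatorname{div}X\\ \nabla'h\end{pmatrix},\qquad
H=\begin{pmatrix}c^{-2}-(\Gamma u_z^2)^{-1}&-X^T/\Gamma\\-X/\Gamma&u_z^2(I-XX^T/\Gamma)\end{pmatrix}.\tag{3.2}
$$
The Schur complement of the lower block is $c^{-2}-u_z^{-2}$, so $H>0$.

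Let $\chi(x)$ be smooth on $[b_0,s_0]$, equal to 0 near $b_0$ and to 1 near $s_0$. Change variables by
$$s=x+\chi\xi+(1-\chi)b,\qquad y=x-b_0 .$$
Then $\mathcal D=\partial_t+V\partial_x+s^{-1}X_2\partial_\theta$, with $V=(X_1-s-s_t-X_2s_\theta/s)/s_x$. From now on $\partial$ is taken at fixed $x$. The unknowns are
$$
\begin{gathered}
U_1=h-\hat h(x),\qquad U_2=X_1-\hat X_1(x)-(1-\chi)\Big(b+b_t+\frac{X_2b_\theta}{x+b}\Big),\\
U_3=X_2,\qquad U_4=K-K_0 .
\end{gathered}
$$
Near the wall, $V=\hat V+U_2$, where $\hat V=\hat X_1-x$. The boundary conditions are
$$
U_2=0\ \text{ on }x=b_0,\qquad U=\mathcal G(\xi,\partial\xi,w^-)\ \text{ on }x=s_0 .\tag{3.3}
$$
Here $w^-=U^-(t,s_0+\xi,\theta)$, and $\mathcal G$ is analytic with $\mathcal G(0)=0$.

Set
$$w_\tau=(U,\partial U,\xi,\partial\xi,b,\partial b,\partial^2b),\qquad w=(w_\tau,\ \partial_xU_1,\ \partial_xU_2,\ U_2/y,\ y\partial_xU_3,\ y\partial_xU_4).$$
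Split $w=(w',w'')$, where $w''=(U_4,\partial U_4,y\partial_xU_4)$. These are the entries that will not decay in the layer. A function $F(x,w)$ is called *regular* if it is smooth in $x\in[b_0,s_0]$ and holomorphic in $w$ in a fixed ball about 0. It is called *flat* if moreover $F(b_0,0,w'')\equiv0$.

**Lemma 3.1.** (i) *$V/y$ is regular and independent of $w''$. At $w=0$ it is negative and equals $-2+O(y)$.*

(ii) *System (3.1) has the form $\mathcal F(x,w)=0$, where $\mathcal F$ is regular, $\mathcal F(x,0)=0$, and $\mathcal F_1,\mathcal F_2,\mathcal F_3$ are flat. The entry $U_2/y$ occurs only through $(V/y)\,y\partial_xU_3$ in these three components, and through $(V/y)\,y\partial_xU_4$ in $\mathcal F_4$.*

(iii) *For small $w$ the system can be solved as*
$$(\partial_xU_1,\ \partial_xU_2,\ V\partial_xU_3,\ V\partial_xU_4)=\Phi(x,w_\tau),\tag{3.4}$$
*where $\Phi$ is regular, $\Phi(x,0)=0$, and $\Phi_1,\Phi_2,\Phi_3$ are flat.*

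**Proof.** The function $\hat V$ has the sign of $v$. At $x=b_0$, (3.1) gives $\hat h'=0$ and then $\hat X_1'=-1$. This proves (i).

Near the wall the two terms containing $\partial_xU_3$ in $\operatorname{div}X$ cancel. So there $\partial_xU_3$ and $\partial_xU_4$ occur only multiplied by $V$. In the first three equations $K$ enters only through $u_z$, which multiplies quantities that vanish when $x=b_0$ and $w'=0$. This proves (ii).

Finally, the system is affine in the left side of (3.4), with coefficients regular in $(x,w_\tau)$. Its determinant at $w=0$ is $-u_z^2(1+x^2)\Delta\neq0$. ∎

**Lemma 3.2.** *The background shock satisfies the uniform Kreiss–Lopatinski condition, with $z$ as time.*

The proof is in the Appendix.

Let $\mathcal P$ be the part of the linearization of $\mathcal F$, at a given solution, that acts on first derivatives of $U$. Let $\mathcal B(\mathsf U,\mathsf x)=\mathsf U-\mathcal G_{\partial\xi}\partial\mathsf x$. For a fixed $T$, write $\|f\|_d$ for the $L^2$ norm of $e^{-dt}f$ over $\{t\le T\}$, and $\langle f\rangle_d$ for the same norm on $x=s_0$.

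The system is symmetrizable and has characteristics of constant multiplicity. By Lemma 3.2, the following two standard results apply when $w$, $\partial w$ and $\varepsilon$ are small.

* **The Kreiss–Majda estimate** ([18], [19], [1]; Lipschitz coefficients suffice). If $\mathsf U$ is supported near $x=s_0$ and $d$ is large, then, uniformly in $T$,
$$d\|\mathsf U\|_d+d^{1/2}\langle(\mathsf U,\partial\mathsf x,d\,\mathsf x)\rangle_d\lesssim\|\mathcal P\mathsf U\|_d+d^{1/2}\langle\mathcal B(\mathsf U,\mathsf x)\rangle_d .\tag{3.5}$$
* **Local existence.** A $C^\infty$ solution on $\{t\le T\}$ has a unique $C^\infty$ extension to a longer interval. By finite speed of propagation, this follows from [18], [19] near the shock and from [13] near the wall, which is a characteristic, maximally dissipative boundary.

For a weight $\omega$, put $|\mathsf U|_\omega=|(\mathsf U_1,\mathsf U_2,\mathsf U_3)|+\omega|\mathsf U_4|$ and $|w|_\omega=|w'|+\omega|w''|$. Let $\|\cdot\|_{d,\omega}$ be the corresponding norm.

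**Lemma 3.3.** *Let $\mathsf U_2=0$ on the wall. Let either $\omega=1$, or $\omega=y+e^{-at}$ with $(\mathsf U,\mathsf x)=0$ for $t\le0$. Then (3.5) holds without restriction on the support, with $\|\cdot\|_{d,\omega}$ in place of $\|\cdot\|_d$.*

**Proof.** Use a partition of unity in $x$. The operator $\mathcal P$ does not couple $\mathsf U_4$ to the other components, so the commutators are absorbed for large $d$. Near the shock $\omega\asymp1$ and (3.5) applies.

Away from the shock, use the energy identity for (3.2) in the variables $(t,s,\theta)$. It requires bounds only for $\mathcal DH$ and $\operatorname{div}X$, and these are regular functions of $w$. The flux through the body is a multiple of $\mathsf U_1\mathsf U_2=0$. For $\omega\mathsf U_4$, use the transport identity and $|\mathcal D\omega|\lesssim\omega$. ∎

No bound for $\partial_xU_3$ or $\partial_xU_4$ near the wall has been used here.

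## §4. A weighted decay estimate for the linearized problem

Linearizing $\mathcal F=0$ and (3.3) in $(U,\xi)$ at the background gives a problem
$$
\mathcal L(U,\xi)=\mathsf f,\qquad U_2|_{x=b_0}=0,\qquad \big(U-\mathcal G'(0)(\xi,\partial\xi,0)\big)\big|_{x=s_0}=\mathsf g .\tag{4.1}
$$
Replacing $U$ by $U-\chi\xi\,(\hat h',\hat X_1',0,0)$ removes $\xi$ from the interior equations. Up to invertible matrices depending on $x$, they are then the linearized isentropic Euler equations.

Consider modes $R^\lambda e^{ik\theta}(\dot u,\dot v,\dot u_\theta,\dot h)(\varphi)$, and put
$$\Lambda=\lambda+1,\qquad \sigma=\operatorname{Re}\Lambda>0,\qquad l=|\Lambda+1| .$$
We write $\equiv$ for equality up to source terms. With $\dot K=u\dot u+v\dot v+\dot h$ and $F=\mu(\dot v+v\dot h/c^2)$, the equations are
$$
\begin{gathered}
(\lambda u+v\partial_\varphi)\dot K\equiv0,\qquad u(\Lambda\dot v-\dot u')+\dot K'\equiv0,\\
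(\Lambda u+v\partial_\varphi)(\dot u_\theta\sin\varphi)+ik\dot h\equiv0,\qquad F'+(\Lambda+1)\mu\Big(\dot u+\frac{u\dot h}{c^2}\Big)+\frac{ik\mu\dot u_\theta}{\sin\varphi}\equiv0 .
\end{gathered}
$$
Introduce the unknowns $\Psi=(\dot u-\dot K/u)/\Lambda$ and $Z=\dot u_\theta\sin\varphi-ik\Psi$, and the coefficients
$$\beta=-\frac{uv}{c^2\Delta}\ge0,\qquad Q=\frac{\mu(q^2-c^2)}{c^2\Delta}>0,\qquad P=\Lambda(\Lambda+1)Q+\frac{k^2\mu}{\sin^2\varphi}.$$
Then $\dot h=-\Lambda u\Psi-v\dot v$ and $\dot v=F/(\mu\Delta)-\Lambda\beta\Psi$. The system becomes triangular:
$$
(\lambda u+v\partial_\varphi)\dot K\equiv0,\qquad(\Lambda u+v\partial_\varphi)Z\equiv-\frac{ikv^2\dot K}{\Lambda u^2},\tag{4.2}
$$
$$
\begin{aligned}
\Psi'&=\frac F{\mu\Delta}-\Lambda\beta\Psi+r_1,&\qquad r_1&\equiv\frac{v\dot K}{\Lambda u^2},\\
F'&=P\Psi-(\Lambda+1)\beta F+r_2,& r_2&\equiv-\frac{(\Lambda+1)\mu\dot K}u-\frac{ik\mu Z}{\sin^2\varphi}.
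\end{aligned}\tag{4.3}
$$
The wall condition is $F(\varphi_c)=0$.

Let the shock be $\varphi=\varphi_s+\eta R^\lambda e^{ik\theta}$, and put
$$Y=-J\eta,\qquad \kappa=\frac{(\gamma-1)J\cot\varphi_s}{c_s^2},\qquad S_s=\frac{u_s}2-\frac{K_0}{u_s}.$$
The upstream normal speed changes by $u\Lambda\eta$. So $\dot A/(\gamma A)=-\kappa\Lambda Y$ by (2.1). Continuity of the tangential velocity gives, for the physical flow, $\dot u=\Lambda Y$ and $\dot u_\theta\sin\varphi=ikY$. Conservation of mass shows that the physical $\rho v$ changes by
$$(\Lambda+1)(\rho-\rho_0)u\eta=-(\Lambda+1)\rho Y\cot\varphi_s .$$
After the substitution of §3, the four shock conditions read
$$
\begin{gathered}
\dot K_s\equiv\kappa\Lambda K_0Y,\qquad Z_s\equiv-ik\kappa S_sY,\qquad \Psi_s\equiv(1+\kappa S_s)Y,\\
F_s\equiv-\mu_s\big((\Lambda+1)\cot\varphi_s+\tfrac12\kappa v_s\Lambda\big)Y .
\end{gathered}\tag{4.4}
$$
In the absence of sources, (4.2) gives $\dot K=\kappa\Lambda K_0Yf$ and $Z=-ik\kappa YSf$, where
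$$
f=(m/m_s)^{\lambda/2},\qquad uS+vS'=K_0v^2/u^2,\quad S(\varphi_s)=S_s .\tag{4.5}
$$

Let $\varpi=\exp(-\int_\varphi^{\varphi_s}\beta)\le1$. Consider (4.3) with $F(\varphi_c)=0$ and with $F+(\Lambda+1)\mu\Psi\cot\varphi$ prescribed at $\varphi_s$. For $\zeta=\varpi^\Lambda\Psi$, this is a Robin problem for the operator $-(\varpi\mu\Delta\zeta')'+\varpi P\zeta$. Its quadratic form is
$$
\mathfrak B=\mathcal K+\Lambda(\Lambda+1)\mathcal M+(\Lambda+1)\mu_s\cot\varphi_s|\zeta_s|^2,
$$
$$
\mathcal K=\int\varpi\mu\Big(\Delta|\zeta'|^2+\frac{k^2|\zeta|^2}{\sin^2\varphi}\Big),\qquad\mathcal M=\int\varpi Q|\zeta|^2 .
$$
All integrals are over $(\varphi_c,\varphi_s)$. The form is coercive, because
$$
\operatorname{Re}\frac{\mathfrak B}{\Lambda+1}=\frac{\sigma+1}{l^2}\mathcal K+\sigma\mathcal M+\mu_s\cot\varphi_s|\zeta_s|^2 .\tag{4.6}
$$

From now on let $\zeta$ be the unique solution of
$$
(\varpi\mu\Delta\zeta')'=\varpi P\zeta,\qquad\zeta'(\varphi_c)=0,\qquad\big(\mu\Delta\zeta'+(\Lambda+1)\mu\zeta\cot\varphi\big)_s=1 .
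$$
Put $\Psi^*=\varpi^{\Lambda+1}\zeta$ and $F^*=\varpi^{\Lambda+1}\mu\Delta\zeta'$. Then
$$
\begin{gathered}
F^*=\mu\Big(\Delta{\Psi^*}'+(\Lambda+1)\frac{uv}{c^2}\Psi^*\Big),\qquad {F^*}'=P\Psi^*+\Lambda\beta F^*,\\
(\Psi F^*-F\Psi^*)'=r_1F^*-r_2\Psi^* .
\end{gathered}\tag{4.7}
$$
With $G=\Lambda(\Lambda+1)K_0/u+k^2S/\sin^2\varphi$, we define
$$
D(\lambda,k)=1+\kappa\Big\{S_sF_s^*+\tfrac12\mu_sv_s\Lambda\Psi_s^*-\int\frac{K_0v}{u^2}fF^*-\int\mu fG\Psi^*\Big\}.\tag{4.8}
$$
This function is holomorphic in $\operatorname{Re}\lambda>-1$.

**Theorem 4.1.** *Assume (H). There is an integer $L$ such that every smooth solution of (4.1) vanishing for $t\le0$ satisfies, for all $j$ and uniformly in $T$,*
$$
\sum_{i\le j}\Big(\|\partial^i(U,\partial_xU_1,\partial_xU_2)\|_{-a_*}+\langle\partial^i\xi\rangle_{-a_*}\Big)\le C_j\sum_{i\le j+L}\Big(\|\partial^i\mathsf f\|_{-a_*}+\langle\partial^i\mathsf g\rangle_{-a_*}\Big).
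$$

**Proof.** Extend $\mathsf f,\mathsf g$ past $T$ by reflection and cutoff, with comparable norms and support in $t\le T+1$. Take Laplace–Fourier transforms and work in a strip $-a_*\le\operatorname{Re}\lambda\le d$. There the factor $(z/R)^\lambda=\cos^\lambda\varphi$ and its inverse are bounded.

First let $Y$ be given, and solve (4.2) from the shock. If $(\lambda u+v\partial_\varphi)\dot K=r$, multiplication by $\mu\overline{\dot K}$ and the relation $m'=2\mu u$ give
$$\sigma\int_\varphi^{\varphi_s}\mu u|\dot K|^2\le\tfrac12m_s|\dot K_s|^2+\int_\varphi^{\varphi_s}\mu|r||\dot K| .$$
This bounds $\dot K$ in $L^2$, and $Z$ is bounded in the same way. Next solve (4.3) by the Lax–Milgram theorem and (4.6), taking the Robin datum from (4.4).

Only the condition on $\Psi_s$ remains. Integrate the last identity in (4.7) and use the normalization of $\zeta$. The error in that condition is found to be $-D(\lambda,k)Y$ plus a linear functional of the sources. We choose $Y$ so that it vanishes.

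Each of these operations is holomorphic in $\lambda$. By (4.6) and (H), each is bounded by a fixed power of $1+|\lambda|+|k|$. Inverting the transform on $\operatorname{Re}\lambda=-a_*$ and using Plancherel's theorem, we obtain a solution with the stated bound. The normal derivatives are estimated from the linearized form of (3.4).

By shifting the contour, this solution also has finite norms with weight $d$. For large $d$, Lemma 3.3 with $\omega=1$ shows that it equals $(U,\xi)$ for $t\le T$. ∎

**Theorem 4.2.** *Fix $\gamma$, $M_\infty$ and $a_*\in(0,1)$. For small $J$, one has $|D(\lambda,k)-1|\le CJ$ for all $\operatorname{Re}\lambda\ge-a_*$ and $k\in\mathbb Z$.*

**Proof.** We may assume $k\ge0$. In this proof the constants are independent of $J,\lambda,k$, and $\sigma\ge1-a_*$. Since $\kappa\lesssim J$, it suffices to bound the braces in (4.8).

**Step 1. Bounds for $\Psi^*$.** For our $\zeta$ we have $\mathfrak B=\bar\zeta_s$. Hence (4.6) gives
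$$l|\Psi_s^*|+|F_s^*|\lesssim1,\qquad\mathcal K+l^2\mathcal M\lesssim1/\sigma .$$
Put $\mathfrak a=(l+k/\varphi)|\Psi^*|$. We have $|\Psi^*|\le\varpi|\zeta|$, $|{\Psi^*}'|\le\varpi(|\zeta'|+l\beta|\zeta|)$ and $\mu+\mu\Delta\beta^2\lesssim Q$. Therefore
$$\int\mu\mathfrak a^2+\int\frac{\mu\Delta}\varpi|{\Psi^*}'|^2\lesssim\frac1\sigma .\tag{4.9}$$
Also $|f|^2=(m/m_s)^{\sigma-1}$, $\Delta^{-1}=1+\beta|v|/u$ and $\varpi'=\beta\varpi$. Thus
$$\int\mu|f|^2\lesssim\frac1\sigma,\qquad\int\frac{\mu\varpi}\Delta|f|^2\lesssim\frac1\sigma+\int m|f|^2\varpi'\lesssim1 .\tag{4.10}$$

**Step 2. A gain near the cone.** Choose a small $\varphi_0$, independent of $J$, such that
$$\Delta\ge\tfrac12\quad\text{and}\quad\operatorname{Re}P\ge\frac{k^2\mu}{2\sin^2\varphi}\qquad\text{for }\varphi\le2\varphi_0,\ k\ge l .$$
We may assume $\varphi_c\le\varphi_0/2$, so that $|v|\gtrsim1$ for $\varphi\ge\varphi_0$.

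For $k\ge l$, test the equation for $\zeta$ with $\chi_0^2\bar\zeta$, where $\chi_0=1$ for $\varphi\le\varphi_0$ and $\chi_0=0$ for $\varphi\ge2\varphi_0$. This gives
$$\int_{\varphi\le\varphi_0}\varpi\mu\Big(|\zeta'|^2+\frac{k^2|\zeta|^2}{\varphi^2}\Big)\lesssim\int\varpi\mu|\zeta|^2\lesssim\frac1{\sigma k^2}.$$
Let $\mathfrak w=1+k/l$ for $\varphi\le\varphi_0$, and $\mathfrak w=1$ otherwise. Then, for every $k$, (4.9) remains true with the factor $\mathfrak w^2$ in the integrands. Together with (4.10), this yields
$$\int\mu|f|\,\mathfrak w\big((1+\sigma)\mathfrak a+|{\Psi^*}'|\big)\lesssim1 .\tag{4.11}$$
Since $|F^*|\lesssim\mu(\mathfrak a+|{\Psi^*}'|)$, all terms in the braces of (4.8) except the last are now bounded.

**Step 3. The last integral.** For any function $W$, (4.7) and $f'=-\lambda uf/v$ give
$$
\begin{aligned}
\Big\{fW\Big(F^*+\frac{\lambda\mu u}v\Psi^*\Big)\Big\}'={}&\mu fW\Big(\frac{k^2}{\sin^2\varphi}-\frac{\lambda^2u^2}{v^2}-\Lambda(\Lambda+1)\Big)\Psi^*\\
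&+f\Big\{W'F^*+\lambda\Big(\frac{\mu uW}v\Big)'\Psi^*+\frac{\mu uW}{c^2}\big((\Lambda+1)u\Psi^*-v{\Psi^*}'\big)\Big\}.
\end{aligned}\tag{4.12}
$$
Both $\lambda^2$ and $\Lambda(\Lambda+1)$ equal $-l^2+O((1+\sigma)l)$. So the first parenthesis on the right equals
$$\Sigma+O\big((1+\sigma)l/v^2\big),\qquad \Sigma=\frac{k^2}{\sin^2\varphi}+\frac{l^2q^2}{v^2}>0 .$$
We take $W=G/\Sigma$.

By (4.5), $(Sm^{-1/2})'=K_0vu^{-2}m^{-1/2}=O(1)$. Hence $|S|+|vS'|\lesssim\varphi$ and $|G|+|vG'|\lesssim l^2+k^2/\varphi$. Since $|v\Sigma'|\lesssim\Sigma$,
$$|W|+|vW'|\lesssim v^2+\min\Big(1,\ \frac{k|v|}l,\ \frac{k^2v^2}{l^2\varphi}\Big).$$
It follows that
$$\frac{|W|+|vW'|}{|v|}\lesssim\mathfrak w,\qquad \frac{l(|W|+|vW'|)}{v^2}\lesssim\mathfrak w\Big(l+\frac k\varphi\Big).$$
Thus the right side of (4.12) differs from $\mu fG\Psi^*$ by at most a constant times the integrand in (4.11).

Now integrate (4.12). The boundary term at $\varphi_s$ is $O(1)$ by Step 1. The one at $\varphi_c$ vanishes, because $W=O(v^2)$ there. Hence $\int\mu fG\Psi^*=O(1)$. ∎

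## §5. Higher-order weighted estimates in Gevrey norms

Assume the hypotheses of Theorem 1.2. Increasing $a$ if necessary, we may suppose $a>a_*/2$. Fix $\nu_1\in(\nu,\frac2{2-a})$ and $a_1\in(a_*,\min(1,2a))$. Then fix $\delta\in(0,a)$ with
$$\nu_1\le\frac{2-\delta}{2-a},\qquad\delta':=3(L+4)\delta<\min(a_*-a,\ a_1-a_*).\tag{5.1}$$
Choose integers $N_0\ge5+4/\delta$ and $N_1\ge\max(2N_0,L+4)$, and put
$$M_N=(N!)^{\nu_1},\qquad d_N=\delta(N-N_0)_+,\qquad d_N'=\begin{cases}0,&N\le N_1,\\ \delta(N-1),&N>N_1.\end{cases}$$
We take $N_1$ so large that $d_{N_1}$ exceeds the threshold, depending only on the background, that is needed in the proof of Theorem 5.4.

For $t\ge0$ set
$$\omega=y+e^{-at},\qquad E=(1+ye^{2t})^{-a/2},\qquad\vartheta=2^{(\nu_1-1)/4}.$$
Note that $e^{-at}\lesssim E$ and $\omega E\lesssim e^{-at}$.

Consider a smooth solution on $\{t\le T\}$ that vanishes for $t\le0$, and an integer $\bar N\ge\max(2N_1+4,e^{2T})$. With $\varepsilon_1=\varepsilon^{2/3}$, we assume
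$$|\partial^j(U_1,U_2,U_3,\xi)|\le\varepsilon_1e^{-at},\qquad|\partial^jU_4|\le\varepsilon_1E\qquad(j\le N_1+1),\tag{B1}$$
$$\mathcal N_N:=\|\partial^NU\|_{d_N,\omega}+(N+1)^{-1/2}\langle\partial^N(U,\xi,\partial\xi)\rangle_{d_N}\le\varepsilon_1M_N\qquad(N\le\bar N).\tag{B2}$$
All constants below are independent of $\varepsilon$, $T$, $N$ and $\bar N$.

The entries of $w$ are recovered from $w_\tau$ in three successive steps:
$$\partial_xU_{1,2}=\Phi_{1,2},\qquad\frac{U_2}y=\frac1y\int_{b_0}^x\partial_xU_2,\qquad y\partial_xU_{3,4}=\frac{\Phi_{3,4}}{V/y}.\tag{5.2}$$
The pure $w''$-derivatives of a flat function are $O(y+|w'|)$. Hence (B1) and the chain rule give
$$|\partial^jw'|\lesssim\varepsilon_1e^{-at},\qquad|\partial^jw''|\lesssim\varepsilon_1E\qquad(j\le N_1).\tag{5.3}$$
For higher orders we use the following form of the chain rule, proved in the Appendix.

**Lemma 5.1.** *Let $|\partial_w^pF|+|\partial_x\partial_w^pF|\le C_0^{p+1}M_p$ for small $w$ and all $p$. Suppose that, for a sufficiently small $\varepsilon_*$ and all $j\le N/2$,*
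$$|\partial^jw|_\omega\le\varepsilon_*e^{-at}\vartheta^jM_je^{d_j't}.\tag{5.4}$$
*If $F$ is flat or independent of $w''$, then $R_N=\partial^N[F(x,w)]-F_w\partial^Nw$ satisfies*
$$|R_N|\lesssim\varepsilon_*N^{1-\nu_1}M_N\sum_{\ell=1}^{N-1}\vartheta^{\ell-N}e^{(d_N-d_{\ell+1})t}\frac{|\partial^\ell w|_\omega}{M_\ell}.\tag{5.5}$$
*For general $F$, the same bound holds for $\omega|R_N|$. Only those entries of $w$ on which $F$ depends are involved.*

In particular, for $r\ge0$, and with the same convention for general $F$,
$$
\|\partial^\ell w\|_{d_{\ell+1},\omega}\lesssim\varepsilon_1(\ell+1)^rM_\ell\ \ (\ell<N)\quad\Longrightarrow\quad\|R_N\|_{d_N}\lesssim\varepsilon_*\varepsilon_1N^{r+1-\nu_1}M_N .\tag{5.6}
$$
The same implication holds for norms on the shock.

**Lemma 5.2.** *Along every streamline, $\int_{t\ge0}y\,dt\lesssim1$. On a streamline that leaves the shock at $t_0\ge0$, one has $y\asymp e^{-2(t-t_0)}$ and $E\asymp e^{-at_0}$. There is $c_3>0$ such that, in the inner region $y<c_3e^{-2t}$,*
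$$U_4=0,\qquad\partial_xU_3=\Phi_0(x,w'),\tag{5.7}$$
*where $\Phi_0$ is regular and $\Phi_0(x,0)=0$. Everywhere,*
$$|\partial_xU_3|+\omega|\partial_xU_4|\lesssim\frac{\varepsilon_1e^{-at}}{y+e^{-2t}}.\tag{5.8}$$

**Proof.** Along a streamline, $\frac d{dt}\log y=V/y$. By Lemma 3.1 and (5.3), this is bounded above by a negative constant and equals $-2+O(y+e^{-at})$. The first two assertions follow.

Consequently, for small $c_3$, all streamlines through the inner region come from the background flow in $t<0$. They carry $K=K_0$ and, by Helmholtz's theorem, no vorticity. The relation $\partial_s(su_zX_2)=\partial_\theta(u_zX_1)$, written in the new variables, can be solved for $\partial_xU_3$. This gives (5.7).

Estimate (5.8) follows from (5.7) in the inner region, and from (5.3) outside it. ∎

**Lemma 5.3.** *Estimate (5.4) holds for $j\le\bar N-4$ with $\varepsilon_*=C\varepsilon_1$, and*
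$$\|\partial^\ell w\|_{d_{\ell+1},\omega}\lesssim\varepsilon_1M_{\ell+1}\qquad(\ell\le\bar N-1).\tag{5.9}$$
*Moreover, for $j\le\bar N-4$ and $\ell\le\bar N$,*
$$|\partial^jw^-|\lesssim\varepsilon e^{-t}\vartheta^jM_je^{d_j't},\qquad\langle\partial^\ell w^-\rangle_{d_\ell}\lesssim\varepsilon(\ell+1)^{1/2}M_\ell .\tag{5.10}$$

**Proof.** Suppose first that (5.4) is known up to order $\ell/2$ with some small $\varepsilon_*$. For $w_\tau$, (5.9) follows from (B2) and (1.2). It passes through the three steps of (5.2) by (5.6) with $r=\nu_1$ and by Hardy's inequality. The constants do not depend on $\varepsilon_*$.

In the inner region we apply the same argument to (5.7). Outside it, $1/(y\omega)\lesssim e^{3t}$. Hence
$$\|\partial^\ell(U,\partial_xU)\|_{d_{\ell+1}+3}\lesssim\varepsilon_1M_{\ell+1}.\tag{5.11}$$

We now prove (5.4) by induction on $j$. For $j\le N_1$ it follows from (5.3). For $j>N_1$, the induction hypothesis gives (5.11) for $\ell\le j+3$, since $(j+3)/2<j$. Apply the embedding $H^1_x(H^2_{t,\theta})\subset L^\infty$ on the slab $[t-1,t]$. As $\delta(N_0-5)\ge4$, we obtain
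$$|\partial^jw_\tau|\lesssim\varepsilon_1M_{j+4}e^{(d_{j+4}+3)t}\lesssim\varepsilon_1e^{-at}\vartheta^jM_je^{d_j't}.$$
This bound passes through (5.2) by (5.5), because $d_j-d_{\ell+1}+d_\ell'\le d_j'$. The resulting constant is independent of $j$ and $\varepsilon_*$, so the induction closes.

For (5.10), assumption (1.2) and $\nu<\nu_1$ give
$$|\partial^i\partial_s^pU^-|\lesssim\varepsilon e^{-t}2^{-i}M_iM_p .$$
In $\partial^\ell w^-$, let $i$ derivatives fall on the explicit variables $(t,\theta)$ and the other $\ell-i$ act through $\xi$. Apply Lemma 5.1 to the latter, with the explicit variables frozen. Then sum over $i$, using $\binom\ell iM_iM_{\ell-i}\le M_\ell$. ∎

**Theorem 5.4.** *For $N_1\le N\le\bar N$, one has $\mathcal N_N\lesssim(\varepsilon+\varepsilon_1^2)M_N$.*

**Proof.** Apply $\partial^N$ to $\mathcal F=0$ and to (3.3). We use Lemma 3.3 for $(\partial^NU,\partial^N\xi)$ with $d=d_N\asymp N$.

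**Step 1. The interior equation.** By flatness, the coefficient of $\partial^NU_4$ in the first three equations is $O(\omega)$. Lemma 3.1(ii) and (5.8) therefore give
$$
\begin{aligned}
|\mathcal P\partial^NU|_\omega\le{}&C\big(|\partial^NU|_\omega+|\partial^N(\xi,\partial\xi)|\big)+C|\partial^N(b,\partial b,\partial^2b)|\\
&+|R_N|_\omega+C'\varepsilon_1\frac{e^{-at}|\partial^NU_2|}{y+e^{-2t}} ,
\end{aligned}\tag{5.12}
$$
where $C$ depends only on the background. The first group is absorbed by the left side of the energy estimate, since $d_N\ge d_{N_1}$ is large. The terms in $b$ have norm $O(\varepsilon M_N)$. By (5.9) and (5.6) with $r=\nu_1$,
$$\|R_N\|_{d_N,\omega}\lesssim\varepsilon_1^2NM_N .$$

**Step 2. The layer term.** Define $t_N$ by $e^{(2-a)t_N}=N$. For $t\le t_N$, the last term in (5.12) is at most $C'\varepsilon_1N|\partial^NU_2|$. Its norm over this range is $O(\varepsilon_1^2NM_N)$.

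The range $t>t_N$ is empty if $N=\bar N$. For $N<\bar N$, we bound the term there by $C'\varepsilon_1e^{-at}|\partial^N(U_2/y)|$. Since $d_{N+1}=d_N+\delta$, (5.9) bounds its norm by a constant times
$$\varepsilon_1^2e^{-(a-\delta)t_N}M_{N+1}\lesssim\varepsilon_1^2N^{\nu_1-\frac{a-\delta}{2-a}}M_N\le\varepsilon_1^2NM_N .$$
The last inequality is the first condition in (5.1).

**Step 3. The shock.** We have
$$\mathcal B(\partial^NU,\partial^N\xi)=\mathcal G_\xi\partial^N\xi+\mathcal G_{w^-}\partial^Nw^-+R_N .$$
The first term is absorbed, because of the extra factor $d$ multiplying $\mathsf x$ in (3.5). By (5.10) and (5.6) with $r=\frac12$, the other two have norm $O((\varepsilon+\varepsilon_1^2)N^{1/2}M_N)$.

Inserting these bounds into Lemma 3.3 and dividing by $d_N$ proves the theorem. ∎

## §6. Proofs of Theorems 1.1 and 1.2

**Proof of Theorem 1.2.** We first improve (B1). Note that $\varepsilon_1^2\le\varepsilon$.

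**Step 1. Interpolation.** Since $e^{-at}\lesssim E$ and $\delta N_1\ge1$, Lemma 5.3 shows that the bounds (5.3) hold up to order $2N_1$ with an extra factor $e^{3\delta N_1t}$. At fixed $x$, interpolate in the sup norm on $[t-1,t]\times\mathbb T$ between the orders $N_1$ and $2N_1$. This gives
$$|\partial^jw'|\lesssim\varepsilon_1e^{(\delta'-a)t},\qquad|\partial^jw''|\lesssim\varepsilon_1Ee^{\delta't}\qquad(j\le N_1+L+4).\tag{6.1}$$

**Step 2. The pressure, the normal velocity and the shock.** The pair $(U,\xi)$ solves (4.1) with sources that consist of terms linear in the data and terms at least quadratic in $(w,w^-)$. In a derivative of order $j\le N_1+L+4\le2N_1$, at most one factor has order above $N_1$. So (5.3), (6.1) and (5.10) give
$$|\partial^j\mathsf f|\lesssim\varepsilon e^{-t}+\varepsilon_1^2E^2e^{\delta't},\qquad|\partial^j\mathsf g|\lesssim\varepsilon e^{-t}+\varepsilon_1^2e^{(\delta'-2a)t}.$$
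The function $E^2$ does not decay at the wall. However, $E^2\le(ye^{2t})^{-a_1/2}$ and $a_1<1$, so its $L^2_x$ norm is $O(e^{-a_1t})$.

Since $a_1-\delta'>a_*$, Theorem 4.1 and Sobolev's inequality yield
$$|\partial^j(U_1,U_2,\xi)|\lesssim\varepsilon e^{-a_*t}\qquad(j\le N_1+2).\tag{6.2}$$
By (3.3), it follows that $|\partial^jU|\lesssim\varepsilon e^{-a_*t}$ on the shock for $j\le N_1+1$.

**Step 3. The Bernoulli function.** Let $j\le N_1+1$. Since $\mathcal DU_4=0$, the function $\mathcal D\partial^jU_4$ is a sum of products
$$\partial^i(V/y,\ X_2/s)\cdot\partial^{j-i}w'',\qquad i\ge1 .$$
It is therefore $O(\varepsilon_1^2Ee^{(\delta'-a)t})$, where $\delta'<a$. On a streamline that leaves the shock at $t_0\ge0$, integration and Lemma 5.2 give
$$|\partial^jU_4|\lesssim\varepsilon e^{-at_0}\lesssim\varepsilon E .$$
On the other streamlines $U_4$ and its derivatives vanish.

**Step 4. The cross-flow.** The third equation of (3.1) reads
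$$\mathcal DU_3+\Theta U_3=-\frac1{su_z^2}\Big(\partial_\theta U_1-\frac{s_\theta}{s_x}\partial_xh\Big),\qquad\Theta=\frac{X_1}s-\frac{\mathcal Th}{u_z^2}.$$
The function $\Theta-1$ is flat, so $\Theta=1+O(\omega)$. Apply $\partial^j$ with $j\le N_1+1$. By (6.1) and (6.2),
$$|(\mathcal D+\Theta)\partial^jU_3|\lesssim\varepsilon e^{(\delta'-a_*)t}+\varepsilon_1^2e^{(\delta'-2a)t}\lesssim\varepsilon e^{-at}.$$
Along streamlines $\int\omega\,dt\lesssim1$, and $a<1$. Integrating from the shock or from $t=0$ gives $|\partial^jU_3|\lesssim\varepsilon e^{-at}$.

**Step 5. Continuation.** We have shown that (B1) holds with $C\varepsilon$ in place of $\varepsilon_1$. This implies the same improvement of (B2) for $N<N_1$, because $\omega E\lesssim e^{-at}$. Theorem 5.4 gives it for $N\ge N_1$.

Let $[0,T^*)$ be the maximal interval of smooth existence. Fix $T_0<T^*$ and any $\bar N\ge\max(2N_1+4,e^{2T_0})$. The finitely many quantities in (B1) and (B2) are continuous in $T$ and vanish at $T=0$. If $C\varepsilon<\varepsilon_1$, the improved bounds therefore hold up to $T_0$. Since $T_0$ and $\bar N$ are arbitrary, Lemma 5.3 holds for every order on $[0,T^*)$.

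Suppose that $T^*<\infty$. By (3.4) and (5.7), $\partial_xU$ is a smooth function of $(x,w_\tau)$ in the inner region. The same is true outside it, where $|V|\gtrsim e^{-2T^*}$. Induction on the number of $x$-derivatives shows that all derivatives of the solution are bounded. So it extends smoothly to $t=T^*$, and beyond by local existence. Hence $T^*=\infty$. Uniqueness follows from local uniqueness.

Finally, we return to the physical flow. The pressure and the flow direction are functions of $h$ and $X$, and $|s-x|\lesssim\varepsilon e^{-at}$. Thus (5.3), now with $\varepsilon$ in place of $\varepsilon_1$, gives (1.3).

The density and the velocity are functions of $h,X,K,B$. By (1.2) and Lemma 5.2, $|B-K_0|\lesssim\varepsilon E$. Since $ye^{2t}\asymp z\mathfrak d$, we obtain (1.4). ∎

**Proof of Theorem 1.1.** Take $a_*=(1+a)/2$. By §2, the weak flow past a sufficiently slender cone has $u_z>c$ and arbitrarily small $J$. Theorem 4.2 then gives $|D|\ge\frac12$ for $\operatorname{Re}\lambda\ge-a_*$. So (H) holds and Theorem 1.2 applies. ∎

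## Appendix

**Proof of Lemma 3.2.** No characteristic leaves the shock on the upstream side, and the Bernoulli function $B$ decouples. Downstream, one acoustic mode and two convected modes leave the shock.

Freeze the coefficients at the shock and use Cartesian axes along $e_R,e_\varphi,e_\theta$. Let $\lambda$ and $ik$ be the tangential frequencies, with $\operatorname{Re}\lambda\ge0$, $k\in\mathbb R$ and $(\lambda,k)\ne0$. Eliminating $\dot v'$ between the mass equation and the normal momentum equation gives
$$\Delta\dot h'-\lambda\frac{uv}{c^2}\dot h+\lambda u\dot v-v(\lambda\dot u+ik\dot u_\theta)=0 .$$
The convected modes have $\dot h=0$. For the acoustic mode leaving the shock, the first two terms add up to $\Xi\dot h$, where
$$\Xi=\big(\lambda^2(q^2/c^2-1)+\Delta k^2\big)^{1/2}.$$
The branch has positive real part for $\operatorname{Re}\lambda>0$ and is extended by continuity. So, on the whole stable subspace,
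$$\Xi\dot h+\lambda u\dot v-v(\lambda\dot u+ik\dot u_\theta)=0 .\tag{A.1}$$
This relation is unchanged when a multiple of $(u,v,0)$ is added to the velocity perturbation. We may therefore use the physical velocity in it.

Write $J'=dJ/dv_1$. For a front displacement $\eta$, (2.1) gives
$$\dot u=-J\lambda\eta,\qquad\dot u_\theta=-ikJ\eta,\qquad\dot v=J'u\lambda\eta,\qquad\dot h=p_1\lambda\eta,$$
where $p_1=(u/\rho)\,dp/dv_1>0$. Thus (A.1) becomes $D_0\eta=0$, with
$$D_0=p_1\lambda\Xi+p_2\lambda^2+v_2Jk^2,\qquad p_2=u^2J'-v_2J .$$
By (2.1), $c^2\Delta J'=v_2J(1+c_0^2/v_1^2)>v_2J$. Hence
$$p_2>v_2J\,(q^2/c^2-1)/\Delta>0 .\tag{A.2}$$

There are three cases.

* If $\operatorname{Re}\lambda>0$, then $\operatorname{Re}(D_0/\lambda)>0$.
* If $\lambda=i\tau$ and $\Xi>0$, then either $\tau\neq0$ and $\operatorname{Im}D_0\ne0$, or $\tau=0$ and $D_0=v_2Jk^2>0$.
* Otherwise $\lambda=i\tau$ with $\Delta k^2\le\tau^2(q^2/c^2-1)$. Then $\lambda\Xi\le0$, and (A.2) gives $D_0<0$.

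In all cases $\eta=0$, and the perturbation vanishes. ∎

**Proof of Lemma 5.1.** Faà di Bruno's formula gives
$$R_N=N!\sum_{p\ge2}\frac{\partial_w^pF}{p!}\sum_{\substack{j_1+\dots+j_p=N\\ j_i\ge1}}\operatorname{Sym}\bigotimes_{i=1}^p\frac{\partial^{j_i}w}{j_i!}.$$
At the cost of a factor $p$, assume that $\ell=j_p$ is the largest index. The other indices are then at most $N/2$. Since $\omega\ge e^{-at}$, (5.4) bounds each of those factors by $\varepsilon_*\vartheta^{j_i}M_{j_i}e^{d'_{j_i}t}$.

Suppose that $F$ is flat and the highest factor is of type $w''$. If another factor is of type $w'$, it supplies an extra $e^{-at}\le\omega$. If none is, the derivative of $F$ is $O(y+|w'|)=O(\omega)$. So in all cases of the lemma, the highest factor may be measured in $|\cdot|_\omega$.

Next, $\sum_{i<p}d'_{j_i}\le d_N-d_{\ell+1}$. Indeed, the left side vanishes unless $\ell>N_1$, and in that case the right side is $\delta(N-\ell-1)$.

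For $1\le j\le\ell'$ we have $\binom{\ell'+j}j\ge(\ell'+1)2^{j-1}$. Applying this repeatedly gives
$$\frac{N!}{\ell!\,j_1!\cdots j_{p-1}!}\ge(\ell+1)\,p!\,2^{N-\ell-p}.$$
After $M_N/M_\ell$ is factored out, this multinomial coefficient occurs to the power $1-\nu_1$. Its factor $p!$ cancels the growth $M_p/p!$ coming from $F$. Hence each term is at most a constant times
$$(C\varepsilon_*)^{p-1}(\ell+1)^{1-\nu_1}\vartheta^{-3(N-\ell)}e^{(d_N-d_{\ell+1})t}\frac{M_N}{M_\ell}|\partial^\ell w|_\omega .$$
The sum of $(C\varepsilon_*)^{p-1}$ over all compositions of $N-\ell$ is $C\varepsilon_*(1+C\varepsilon_*)^{N-\ell-1}$. For small $\varepsilon_*$, this is at most $C\varepsilon_*\vartheta^{N-\ell}$. Finally, $(\ell+1)^{1-\nu_1}\lesssim N^{1-\nu_1}\vartheta^{N-\ell}$. This proves (5.5). ∎
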